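\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\MP}{MP}
\DeclareMathOperator{\SR}{SR}

\title{The Smoothed Complexity of Local Search\\ on Multilinear Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local search for binary polynomial optimization flips one variable at a time, and thereby follows edges of the multilinear polytope and of its standard relaxation. For quadratic polynomials, a small random perturbation of the coefficients makes every such search stop in quasi-polynomial time. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis, and Zhang asked whether a similar bound holds in degree three. We show that it fails, even for the standard algorithms and for typical starting points. We construct cubic polynomials in $n$ variables on which, after an inverse polynomial perturbation, steepest ascent from a uniformly random point takes $2^{n^{\Omega(1)}}$ steps with high probability. The same holds for the random, cyclic, and least-index rules, and for every rule with a prescribed polynomial bound on how long it may ignore an improving variable. From a suitable starting point it holds for all rules. Moreover, predicting the result of the search remains PSPACE-hard after the perturbation. The proof builds a polynomial on which the search measures the perturbation to exponential precision, cancels it, and then runs an arbitrary computation.
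\end{abstract}

\noindent\textbf{Keywords:} Multilinear polytope, Local search, Smoothed analysis, Steepest ascent, Pivot rules, Max-3SAT

\section{Introduction}
The simplest heuristic for maximizing a polynomial over binary points changes one variable at a time, as long as the value increases. It walks along edges of the multilinear polytope, whose one-skeleton was recently studied by Del Pia and Xu \cite{DX26}. They showed that short paths exist in every degree. A search that is guided by the objective need not find them, and in the worst case it takes exponential time already for quadratic polynomials \cite{SY91}. The standard explanation for its speed in practice is smoothed analysis \cite{ST04}: the bad instances are fragile, and a little noise destroys them. In this paper we show that this explanation stops at degree two.

\paragraph{Problem setup.} As in \cite{DK17}, a hypergraph $H=(V,E)$ records the monomials of degree at least two, and its \emph{rank} is the largest size of an edge. We write $n:=|V|$. For $c\in\mathbb R^{V\cup E}$, the function to be maximized over $\{0,1\}^V$ is
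\[
f(x)=\sum_{v\in V}c_vx_v+\sum_{e\in E}c_e\prod_{v\in e}x_v .
\]
A \emph{perturbed instance} consists of $H$, a number $\sigma>0$, and \emph{base coefficients} $\bar c\in[-1+\sigma,1-\sigma]^{V\cup E}$. Its coefficients are $c=\bar c+\xi$, where the entries of $\xi$ are independent and uniform on $[-\sigma,\sigma]$. Thus each coefficient lies in $[-1,1]$ and has density at most $\phi:=1/(2\sigma)$.

\paragraph{Definitions.} The \emph{field} of a node $v$ at $x$ is $f(x|_{x_v=1})-f(x|_{x_v=0})$. The \emph{gain} of $v$ is the change of $f$ when $x_v$ is flipped. It equals the field if $x_v=0$, and its negative if $x_v=1$. A node is \emph{improving} if its gain is positive. An \emph{ascent} is a sequence of flips of improving nodes, and it is \emph{maximal} if no node is improving at its end. A \emph{pivot rule} chooses the next flip. We consider the following rules, where $k$ is a fixed positive integer:
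\begin{itemize}
\item[(a)] \emph{steepest ascent}, which flips a node of largest gain,
\item[(b)] the \emph{random rule}, which flips a uniformly random improving node,
\item[(c)] the \emph{least-index rule}, which flips the first improving node in an order that is part of the instance,
\item[(d)] any rule of \emph{delay} at most $n^k$, meaning that no node stays improving for $n^k$ consecutive steps without being flipped.
\end{itemize}
For example, the rule that scans the nodes cyclically has delay at most $n$.

The points of $\{0,1\}^V$ correspond to the vertices of the multilinear polytope $\MP(H)$, which are also the integral vertices of its standard relaxation $\SR(H)$. By \cite[Theorem~2]{DX26}, each flip moves along an edge of both polytopes. Hence an ascent is a monotone path in both one-skeletons. If the objective is ignored, any two of these vertices are at most $n$ flips apart, and for suitable bases each flip is a single pivot \cite[Theorem~11]{DX26}.

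\paragraph{The graph case.} In degree two, noise makes all ascents short. Improving on Etscheid and R\"oglin \cite{ER17}, Chen et al.\ proved the following bound.
\begin{theorem}[{\cite[Theorem~1.2]{CGVYZ20}}]\label{thm:graph}
In a perturbed instance of rank two, with probability $1-o(1)$ every ascent has at most $\phi\,n^{O(\sqrt{\log n})}$ steps.
\end{theorem}
\noindent They asked whether a similar result holds for Max-3SAT, and whether any maximum constraint satisfaction problem has instances and distributions that force superpolynomial behavior \cite[Section~6]{CGVYZ20}. Since $\prod_{v\in e}x_v$ is one minus the truth value of the clause $\bigvee_{v\in e}\neg x_v$, a perturbed instance of rank three is an instance of Max-3SAT in their model, in which weights lie in $[-1,1]$.

\paragraph{The cubic case.} Our main result answers both questions. It applies to the rules that are used in practice, and the starting point does not depend on the perturbation.
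\begin{theorem}\label{thm:main}
There is a constant $\eta>0$ with the following property. For every $k$ and infinitely many $n$, there is a perturbed instance of rank three with $n$ nodes and $\sigma\ge n^{-O(k)}$ on which each of the rules {\rm(a)--(d)}, started at $0$ or at a uniformly random point, takes at least $2^{n^\eta}$ steps with probability $1-o(1)$.
\end{theorem}
\noindent By Theorem~\ref{thm:graph}, three is the smallest rank for which this can hold. If the starting point may depend on the perturbation, no pivot rule helps.
\begin{theorem}\label{thm:all}
In the instances of Theorem~\ref{thm:main}, with probability $1-o(1)$ there is a point from which every maximal ascent has at least $2^{n^\eta}$ steps.
\end{theorem}
\noindent The long ascents can carry out any computation in polynomial space.
\begin{theorem}\label{thm:pspace}
Fix $k$ and a language in {\rm PSPACE}. In polynomial time one can map each word to a perturbed instance of rank three with $\sigma\ge n^{-O(k)}$ and a node $v^*$, so that the following holds with probability $1-o(1)$. Each of the rules {\rm(a)--(d)}, started at $0$, ends with $x_{v^*}=1$ if and only if the word is in the language.
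\end{theorem}
\noindent Table~\ref{tab:summary} sets these results beside the graph case.

\begin{table}[t]
\centering
\caption{Perturbed instances with inverse polynomial $\sigma$. All entries hold with probability $1-o(1)$. Those for graphs hold for every instance, by Theorem~\ref{thm:graph}. Those for rank three hold for the instances constructed here.}\label{tab:summary}
\small\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lll@{}}
\hline
 & Graphs & Hypergraphs of rank three\\ \hline
Steepest ascent, random start & $\le n^{O(\sqrt{\log n})}$ & $\ge2^{n^\eta}$ (Thm.~\ref{thm:main})\\
Rules (b)--(d), random start & $\le n^{O(\sqrt{\log n})}$ & $\ge2^{n^\eta}$ (Thm.~\ref{thm:main})\\
Best rule, worst start & $\le n^{O(\sqrt{\log n})}$ & $\ge2^{n^\eta}$ (Thm.~\ref{thm:all})\\
Predicting the result & quasi-polynomial time & PSPACE-hard (Thm.~\ref{thm:pspace})\\ \hline
\end{tabular}
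\end{table}

\paragraph{Self-calibration.} Consider many monomials $x_ux_vy_i$ with random coefficients $w_i$. Once the variables $y_i$ are fixed, they add the subset sum $\sum_iw_iy_i$ to the coefficient of $x_ux_v$. Random subset sums are exponentially dense \cite{Lue98}, so some choice of $y$ cancels the perturbation and restores a quadratic worst-case instance. Michel and Scott \cite{MS23} used subset sums in this way to tune the gains of single nodes.

This idea provides a bad starting point, but it does not say how a given rule would get there. The search must solve random subset sum problems to exponential precision. It does not know the numbers involved, and it has only polynomially many steps whose gain is as large as the noise. We overcome this by bootstrapping. A quadratic polynomial that has been tuned to precision $2^{-m}$ can act as a computer for about $2^m$ steps, which suffices to solve subset sum problems to about the same precision. Polynomially many exact comparisons, which the pivot rule makes for us, then improve the precision by a large polynomial factor. This factor exceeds all losses, so the computer can be tuned again and run twice as long.

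\paragraph{Related work.} Without perturbation, local search for quadratic polynomials is PLS-complete, all ascents from some point can be exponentially long, and predicting the result is PSPACE-complete \cite{SY91,PSY90}. With perturbation, polynomial bounds are known for Max-Cut on complete graphs \cite{ABPW17,BCC21} and on graphs of logarithmic degree \cite{ET11}, and for Max-SAT with bounded occurrence \cite{GGM22}. The closest earlier lower bound is that of Michel and Scott \cite{MS23}. For Max-Cut with moves of up to three nodes, they showed that \emph{some} execution from a random point has $2^{\Omega(\sqrt n)}$ steps. They point out that most implementations do not follow this execution, and they leave the greedy rule open. Christ and Yannakakis \cite{CY23} proved smoothed lower bounds for policy iteration in Markov decision processes. We know of no earlier superpolynomial smoothed lower bound for single flips in polynomials of bounded degree. The simulation of computations by quadratic energy functions is classical \cite{Kre90,SY91,Orp96}, and Lemma~\ref{lem:machine} is a variant of those constructions.

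\paragraph{Organization.} Section~\ref{sec:machine} builds the computer, and Section~\ref{sec:control} shows how to make every ascent execute a given algorithm. Section~\ref{sec:calibration} describes the calibration, and Section~\ref{sec:bounds} derives the lower bounds. Full proofs are in Appendices~\ref{app:machine}--\ref{app:bounds}, one for each section.

\section{A Machine with Small Coefficients}\label{sec:machine}
In this section there is no perturbation. We simulate $T$ iterations of a map by a quadratic polynomial whose coefficients grow only linearly with $T$. The bootstrapping depends on this linear growth.
\begin{lemma}\label{lem:machine}
Let $F:\{0,1\}^d\to\{0,1\}^d$ be computed by a circuit with $S$ gates, and let $T=2^\ell$ with $\ell\ge1$. In time polynomial in $S+d+\ell$ one can construct a quadratic polynomial $g$ with $O(S+d+\ell)$ variables and integer coefficients of absolute value at most $T(S+d+\ell)^{O(1)}$. It has one \emph{alarm} variable and $d$ \emph{output} variables. From $y\in\{0,1\}^d$ one can compute in polynomial time a starting point, with alarm $0$, such that:
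\begin{itemize}
\item[(i)] no gain is zero at any point that an ascent can reach from it,
\item[(ii)] every maximal ascent from it sets the alarm to $1$, and takes at least $T$ steps to do so,
\item[(iii)] from then on the alarm stays $1$, and the output variables are the complements of the bits of $F^T(y)$.
\end{itemize}
\end{lemma}
\noindent\textit{Proof idea.} The polynomial has two halves, each a copy of a circuit that applies $F$ and increments a time stamp. One half is active and frozen, while the other is erased and then evaluates the circuit on the output of the first. The value of $g$ contains a multiple of the active time stamp. Exchanging the two roles therefore earns a fixed amount, which pays for the next round.

\medskip
We call $g$ a \emph{machine}. By (i), a polynomial has the same ascents from the starting point as $g$ if each of its gains differs from that of $g$ by less than one.

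\section{Programming an Ascent}\label{sec:control}
From now on we scale instances so that $\sigma=1$ and the base coefficients are integers. We undo this scaling in Section~\ref{sec:bounds}.
\begin{definition}\label{def:experiment}
A \emph{device} is a perturbed instance of rank at most three. We call its nodes \emph{cells}. An \emph{experiment} is given by a starting point, a set of \emph{free} cells, an \emph{alarm cell}, and an \emph{output cell}. The cells that are not free are \emph{clamped}. From the starting point, one repeatedly flips an improving free cell or, if the alarm cell is $1$, stops and returns the current value of the output cell. The experiment is \emph{stuck} if neither move is possible.
\end{definition}
\noindent We consider deterministic algorithms that learn about a device only through experiments. Each experiment counts as one step of the algorithm, however long it lasts. The next lemma turns such an algorithm into a polynomial. It holds for every outcome of the perturbation and for every pivot rule.
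\begin{lemma}\label{lem:control}
Let a device be given, together with a deterministic algorithm that performs experiments on it and outputs a bit. Let $t$ bound the number of cells, the length of the algorithm, and its number of steps. In polynomial time one can extend the device to a perturbed instance of rank three with $t^{O(1)}$ nodes, among them nodes $z_2,z_3,v^*$. Its base coefficients exceed the largest one of the device by a factor of at most $t^{O(1)}$ in absolute value. Every maximal ascent from a point with $z_2=z_3=0$ executes the algorithm, in the following sense.
\begin{itemize}
\item[(i)] The experiments correspond, in order, to segments of the ascent. Each segment begins with the cells at the starting point of the experiment. Within the segment, every free cell has the same gain as in the device. The only other improving node is one of gain greater than $10$, which is present exactly when the alarm cell is $1$. Flipping it ends the segment and returns the value of the output cell.
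\item[(ii)] Unless an experiment is stuck, the ascent performs all experiments and ends with $x_{v^*}$ equal to the output of the algorithm.
\end{itemize}
\end{lemma}
\noindent\textit{Proof idea.} We write the algorithm as a circuit and evaluate it with variables that change only once. A constant number of polynomially separated scales makes this evaluation immune to the perturbation. Every monomial that links a free cell to the circuit has a factor that vanishes during the experiment, so its random coefficient has no effect. Three further variables first reset everything else to zero.

\section{Self-Calibration}\label{sec:calibration}
Let $b$ be a large integer, and let $m_0$ be the absolute constant of Lemma~\ref{lem:pools} below. We use one machine $g_m$ with $T=2^m$ for each $m$ with $m_0<m\le b+1$.

For $m\le b$, the machine $g_m$ solves subset sum by enumeration. It receives $\hat w_1,\dots,\hat w_m,\hat t\in2^{-2b}\mathbb Z\cap[-40,40]$ and returns a nonempty $S\subseteq[m]$ that minimizes $|\sum_{i\in S}\hat w_i-\hat t|$. One application of its map $F$ compares the current subset with the best one so far and moves to the next subset. The machine $g_{b+1}$ iterates an arbitrary given map with at most $b$ bits and $b$ gates.

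By Lemma~\ref{lem:machine}, there is $L=b^{O(1)}$ such that each $g_m$ has at most $L$ variables and coefficients of absolute value at most $2^mL$. We set
\[
Q:=b^4L^2,\qquad \delta_m:=\frac{2^{-m}}{Q},\qquad \Delta_m:=\frac{2^{-m}}{2b}.
\]

We now describe the device. It has $L$ \emph{working cells}, on which the machines run, and we fix one of them, $u_1$. Let $p$ be a working cell or a pair of working cells. A \emph{selector} on $p$ is a new cell $y$ together with the monomial $y\prod_{u\in p}x_u$, whose coefficient is the \emph{weight} of the selector. A \emph{pool} on $p$ consists of $4b^3Q$ \emph{banks}, each made of $b$ selectors on $p$ with base weight $0$. An \emph{entry} of the pool is a nonempty set of selectors of one bank, and its \emph{value} is the sum of their weights. We \emph{select} an entry by clamping its selectors to $1$. Selectors that are not selected are clamped to $0$. The device consists of:
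\begin{itemize}
\item for all working cells $u\ne v$, the monomial $x_u$ with base coefficient $-20$ and the monomial $x_ux_v$ with base coefficient $0$,
\item one \emph{tuning pool} on each working cell and on each pair of working cells,
\item on each working cell $u$, two families of $2b$ \emph{rung pools}, four \emph{auxiliary pools}, and a \emph{unit selector} whose weight $\rho_u$ has base value $32$,
\item on each pair $\{u_1,u\}$, a \emph{link selector} whose weight $\kappa_u$ has base value $8$,
\item a \emph{timer}, which is the polynomial $(n^\circ+30)g^\circ+x_*(8x_a-4)$ on cells of its own.
\end{itemize}
Here $g^\circ$ is the machine for the identity map on one bit and $T=2^\ell$, it has $n^\circ=O(\ell)$ variables and alarm $x_a$, and $x_*$ is a new cell, the \emph{bell}. We choose $\ell=O(k\log b)$ later, so the timer has at most $b$ cells. The linear coefficients of the selectors have base value $0$ and play no role.

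A \emph{test} of a working cell $u$ is an experiment in which $u$ and the cells of the timer are free. The timer begins at the starting point of $g^\circ$ with $x_*=0$. The alarm cell is the bell, and the output cell is $u$. The following lemma is the only place where the pivot rule matters.
\begin{lemma}\label{lem:test}
Consider a disjoint union of instances built from this device by Lemma~\ref{lem:control}, with $n$ nodes in total and with the working cells ordered first. Suppose that $k\ge2$ and $2^\ell>n^k$. No test is stuck. For each of these devices and each of the rules {\rm(a)--(d)}, there is $\gamma\in[0,6]$ such that, almost surely, every test flips $u$ if and only if the initial gain of $u$ exceeds $\gamma$. The only exception is that, under the random rule, each test errs with probability at most $e^{-n}$.
\end{lemma}
\noindent\textit{Proof idea.} Steepest ascent compares $u$ with the bell, whose gain is the same in all tests. The other rules flip an improving $u$ before the timer runs out, so $\gamma=0$.

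\medskip
We need one property of the perturbation. An \emph{$m$-entry} is an entry that uses only the first $m$ selectors of its bank.
\begin{lemma}\label{lem:pools}
There is an absolute constant $m_0$ such that the following holds with probability $1-e^{-b^2/2}$ or more, for large $b$. For every pool, every $m$ with $m_0\le m\le b$, and every $t\in[-30,30]$, some bank has an $m$-entry whose value is within $\delta_m$ of $t$, while the values of all other $m$-entries of that bank are at distance more than $\Delta_m$ from $t$.
\end{lemma}
\noindent\textit{Proof idea.} The values of two entries have a bounded joint density. Hence a single bank has the property for a given $t$ with probability at least $1/(4bQ)$.

\medskip
The gap between $\Delta_m$ and $\delta_m$ is what drives the bootstrapping. Knowing the weights to precision about $\Delta_m$ is enough to find a short list of entries, one of which has the much higher precision $\delta_m$. Tests then pick out a good entry.
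\begin{proposition}\label{prop:calibration}
There is a deterministic algorithm with $b^{O(1)}$ steps that has the following property. Suppose that the conclusion of Lemma~\ref{lem:pools} holds and that all tests are answered according to one threshold $\gamma\in[0,6]$. Then no experiment is stuck, and in the last experiment the ascents of the free cells are exactly those of $g_{b+1}$, from a prescribed starting point.
\end{proposition}
\noindent\textit{Proof idea.} We proceed in stages $m=m_0,\dots,b$. Stage $m$ runs $g_m$ on the current estimates of the weights to produce short lists of entries. By tests, it picks from these lists entries with values close to $\rho_u/2,\rho_u/4,\dots$. These form a binary scale, against which all weights are measured again, with error $O(b\delta_m)$. The new estimates identify entries of the tuning pools that turn the working cells into $g_{m+1}$.

\section{Lower Bounds}\label{sec:bounds}
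Theorems~\ref{thm:main}--\ref{thm:pspace} are consequences of the following statement.
\begin{theorem}\label{thm:general}
There is an absolute constant $C_0$ such that the following holds for every $k$ and all large $b$. Let $F:\{0,1\}^d\to\{0,1\}^d$, with $d\le b$, be computed by a circuit with at most $b$ gates, and let $y\in\{0,1\}^d$. In time polynomial in $b$ one can construct a perturbed instance of rank three with $b\le n\le b^{C_0}$ and $\sigma\ge b^{-O(k)}$, and a node $v^*$, such that with probability $1-o(1)$:
\begin{itemize}
\item[(i)] each of the rules {\rm(a)--(d)}, started at $0$ or at a uniformly random point, takes at least $2^b$ steps,
\item[(ii)] started at $0$, each of them ends with $x_{v^*}$ equal to the first bit of $F^{2^{b+1}}(y)$,
\item[(iii)] there is a point from which every maximal ascent has at least $2^b$ steps.
\end{itemize}
\end{theorem}
\noindent\textit{Proof idea.} We apply Lemma~\ref{lem:control} to the algorithm of Proposition~\ref{prop:calibration} and take $b$ independent copies. A random point has $z_2=z_3=0$ in at least one of them.

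\medskip
We have not tried to optimize $\eta$, and our perturbation is inverse polynomial rather than constant. For starting points that are independent of the perturbation, the proof needs Lemma~\ref{lem:test}. It therefore does not cover every pivot rule, and it does not cover methods that also use the other edges of $\MP(H)$ or $\SR(H)$.

\clearpage
\appendix
\section{A Machine with Small Coefficients}\label{app:machine}
Throughout the appendices, a variable is \emph{on} if it equals $1$. It is \emph{pushed} to $1$ if its field is positive, and to $0$ if its field is negative. Notation introduced inside a proof is local to that proof.

\begin{proof}[Proof of Lemma~\ref{lem:machine}]
We attach to $y$ a time stamp $t\le T$, written with $\ell+1$ bits. There is a circuit of NAND gates that maps $(t,y)$ to $(t+1,F(y))$ if $t<T$, and to $(t,y)$ if $t=T$. It has $G=O(S+d+\ell)$ nodes, counting its inputs. We may assume that the new values of the inputs $i$ are computed by distinct gates $o(i)$, and that one further gate, the \emph{flag}, is zero exactly when $t=T$. The inputs $0,\dots,\ell$ carry the bits of $t$.

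\medskip\noindent\textit{The polynomial.} There are two \emph{halves} $P\in\{0,1\}$, whose variables we call \emph{atoms}. In each half, an input $i$ has two atoms $x^P_{i,\alpha}$, of \emph{value} $\alpha\in\{0,1\}$. A gate $\nu$ with predecessors $\nu',\nu''$ has four atoms $x^P_{\nu,\alpha,\beta}$, of value $1-\alpha\beta$. Let $X^P_{\nu,\alpha}$ be the sum of the atoms of node $\nu$ in half $P$ that have value $\alpha$. Let $N_P$ be the sum of all atoms of half $P$, and let $\tau_P:=\sum_{i=0}^\ell2^iX^P_{o(i),1}$. Let $\Pi$ be the sum of all products of two distinct atoms of the same node and half. Define
\[
\Gamma:=\sum_{P,i,\alpha}x^P_{i,\alpha}\bigl(2X^{1-P}_{o(i),\alpha}-1\bigr)
+3\sum_{P,\nu,\alpha,\beta}x^P_{\nu,\alpha,\beta}\bigl(2X^P_{\nu',\alpha}+2X^P_{\nu'',\beta}-3\bigr).
\]
There are three more variables $p,q,r$. We write $p_1:=p$ and $p_0:=1-p$, and similarly for $q$ and $r$. With the constants
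\[
M:=30G,\quad A:=MG+1,\quad B:=A+1-2G,\quad K:=B+1,\quad D:=2KT+2M,\quad \Lambda:=4DG,
\]
we let $g$ be the multilinear form of
\[
\Gamma+\sum_P\bigl((Dp_P+2q_P-Mr_P)N_P+Kp_P\tau_P\bigr)-B(p-q)^2-A(q-r)^2-\Lambda(q-p)(q-r)-\Lambda\Pi .
\]
This polynomial is quadratic, and its coefficients are at most $TG^{O(1)}$ in absolute value. It does not change if we exchange the halves and complement $p,q,r$.

Call a point \emph{valid} if $\Pi=0$ and $(p,q,r)\notin\{(0,1,0),(1,0,1)\}$. The two terms with $\Lambda$ vanish at valid points, and they sum to at most $-\Lambda$ at all other points. At a valid point, the field of an atom in $\Gamma$ is at most $9+12G+2\le23G$ in absolute value. It follows that a flip at a valid point changes the terms without $\Lambda$ by less than $3DG$. Hence every flip from a valid point to an invalid one has negative gain.

Half $p$ is \emph{active}. A half is \emph{full} if each of its nodes has exactly one atom on. If the active half is full, its atoms that are on have field at least $D-M-23G>0$, and turning on any other of its atoms leads to an invalid point. So all its atoms have negative gain. A full half \emph{shows} the state formed by the values at the gates $o(i)$.

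At the starting point, $(p,q,r)=(0,0,0)$, half $0$ is full and shows $(0,y)$, and half $1$ is empty. More generally, suppose that $(p,q,r)=(0,0,0)$, that half $0$ is full and shows $(t,y')$, and that half $1$ is empty. We follow an ascent through three phases.

\medskip\noindent\textit{Writing: $(p,q,r)=(0,0,0)$.} Call an atom of half $1$ \emph{correct} if it agrees with the evaluation of the circuit on $(t,y')$. We claim that every atom of half $1$ that is on is correct, and that the predecessors of its node have atoms on. Assume this, and consider the fields in half $1$, which come only from $\Gamma$ and $\Pi$. An atom that is on has field at least $1$. Now consider a node with no atom on, so that its successors have none either. If it is an input, its correct atom has field $1$ and the other has field $-1$. If it is a gate, an atom $x^1_{\nu,\alpha,\beta}$ has field $3(2j-3)+j'$. Here $j=X^1_{\nu',\alpha}+X^1_{\nu'',\beta}$, and $j'\in\{0,2\}$ comes from the inputs of half $0$. This field is nonzero, and it is positive exactly when $j=2$. Hence the improving atoms are the correct atoms of empty nodes whose predecessors are not empty, and the claim is preserved.

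Flipping $q$ leads to an invalid point. The gain of $r$ is $M(G-N_1)-A\le-1$. The gain of $p$ is
\[
D(N_1-G)+K(\tau_1-t)-B .
\]
This is negative if $N_1<G$, because $\tau_1<2T$. If $N_1=G$, it equals $1$ when $t<T$, and $-B<0$ when $t=T$. So half $1$ fills up. If $t=T$, the ascent then ends. Otherwise $p$ flips, and half $1$ is active and shows $(t+1,F(y'))$.

\medskip\noindent\textit{Erasing: $(p,q,r)=(1,0,0)$.} Every atom of half $0$ has field at most $2-M+23G<0$, so these atoms can only turn off, and $\tau_0\le t$. Flipping $r$ leads to an invalid point. The gain of $p$ is $D(N_0-G)+K(\tau_0-t-1)+B\le-1$. The gain of $q$ is $2(G-N_0)+B-A=1-2N_0$. So half $0$ becomes empty, and then $q$ flips.

\medskip\noindent\textit{Releasing: $(p,q,r)=(1,1,0)$.} Every atom of half $0$ is off and has field at most $-M+23G<0$. Flipping $p$ leads to an invalid point. The gain of $q$ is $-1$, and the gain of $r$ is $A-MG=1$. So $r$ flips.

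\medskip
We are now in the initial situation with the halves exchanged, and no gain was zero on the way. Since $T$ is even, after $T$ such rounds half $0$ is active and shows $(T,F^T(y))$. Half $1$ then fills up for the last time. The only atom of value $0$ of a gate is the one with $\alpha=\beta=1$. Let the alarm be this atom of the flag in half $1$. It turns on in the last round and in no earlier round, and it stays on. Let the output variables be the atoms of value $0$ of the gates $o(i)$ of half $0$ that carry $y$. Then (i)--(iii) hold.
\end{proof}

\section{Programming an Ascent}\label{app:control}
\begin{proof}[Proof of Lemma~\ref{lem:control}]
\textit{A normal form.} A \emph{dummy} experiment has no free cell and starts with all cells on, so it stops at once. We replace each experiment by a round of experiments, one for each choice of alarm cell and output cell, all but one of which are dummies. We also add dummy rounds until their number is fixed. The algorithm then becomes a circuit of size $t^{O(1)}$ made of constants, NAND gates, and experiments with prescribed alarm and output cells. An experiment produces one wire, and it receives three wires for each cell $u$. The wire $\mathrm{start}_u$ is the starting value of $u$, and the wires $\mathrm{one}_u$ and $\mathrm{zero}_u$ say whether $u$ is clamped to $1$ or to $0$. We arrange that the last element of the circuit is a NAND gate that computes the complement of the output.

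\medskip\noindent\textit{Steps and events.} We go through the circuit in topological order and create a sequence of \emph{steps}. Each step has one or more \emph{events}. Each event $e$ has two new variables, a \emph{sensor} $s_e$ and a \emph{latch} $a_e$, and a list of \emph{conditions}, which are polynomials of degree at most two. If a step produces a wire $\nu$, its events have values, and $[\nu=\alpha]$ denotes the sum of the latches of its events of value $\alpha$.

A constant is a step with one event. A NAND gate with inputs $\nu',\nu''$ is a step with one event for each $(\alpha,\beta)\in\{0,1\}^2$. This event has value $1-\alpha\beta$ and conditions $[\nu'=\alpha]$ and $[\nu''=\beta]$. An experiment with alarm cell $v$ and output cell $o$ has two new variables $h,h'$, its \emph{keys}, and consists of the following steps:
\begin{enumerate}
\item a step that \emph{commands} $h=1$, followed by one that commands $h'=1$,
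\item for each cell $u$, a \emph{check step} with two events, one with the conditions $[\mathrm{start}_u=1]$ and $hx_u$, and one with the conditions $[\mathrm{start}_u=0]$ and $h(1-x_u)$,
\item a step that commands $h=0$,
\item a \emph{read step} with two events, one of value $1$ with the conditions $h'x_v$ and $h'x_o$, and one of value $0$ with the conditions $h'x_v$ and $h'(1-x_o)$,
\item a step that commands $h'=0$.
\end{enumerate}
A commanding step has a single event. For a key $h$, we write $a_{h,1}$ and $a_{h,0}$ for the latches of the two steps that command it.

Every event $e$ receives some further conditions. The first is the sum of the latches of the previous step, if there is one. Next, there is the condition $1-a_{e'}$ for each other event $e'$ of the same step. Finally, if the previous step commands a key $h$ to be $1$ or $0$, there is the condition $h$ or $1-h$, respectively. Let $d_e$ be the sum of $1-\chi$ over all conditions $\chi$ of $e$. As long as each step has at most one latch on, all conditions take values in $\{0,1\}$. Then $d_e$ is a nonnegative integer, which is zero exactly when all conditions of $e$ hold.

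\medskip\noindent\textit{The polynomial.} Let $\Sigma$ be the sum of all cells, sensors, latches, and keys. We add three variables $z_1,z_2,z_3$ and define
\begin{align*}
\Phi_1&:=\sum_es_e(1-2d_e), & \Phi_5&:=z_2(2z_1-1-2z_1\Sigma),\\
\Phi_2&:=\sum_{\text{experiments}}\sum_ux_u\Bigl(h\bigl(2[\mathrm{start}_u=1]-1\bigr)+h'\bigl([\mathrm{one}_u=1]-[\mathrm{zero}_u=1]\bigr)\Bigr), & \Phi_6&:=-z_1\Sigma,\\
\Phi_3&:=\sum_{\text{keys }h}h(2a_{h,1}-2a_{h,0}-1), & \Phi_7&:=z_1(1-2z_3),\\
\Phi_4&:=\sum_ea_e(2s_e-1), & \Phi_8&:=z_3(2z_2-1).
\end{align*}
These polynomials have integer coefficients and degree at most three, and each of their monomials contains a new variable. The edges of the instance are those of the device together with the monomials of degree at least two of $\Phi_1,\dots,\Phi_8$. Its base polynomial is that of the device plus $\sum_iW_i\Phi_i$, where the $W_i$ are chosen as follows.

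Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients. Let $R_0$ be this norm of the base polynomial of the device, plus the total number of nodes and edges of the instance. Set $W_i:=R_{i-1}+11$ and $R_i:=R_{i-1}+W_i\|\Phi_i\|$. There are only eight levels, so the base coefficients obey the stated bound. If a flip changes some $\Phi_i$ and $i$ is the largest such index, then its gain has the sign of this change and exceeds $10$ in absolute value, whatever the perturbation.

\medskip\noindent\textit{The reset.} By $\Phi_8$, the variable $z_3$ is pushed to the value of $z_2$, and $z_2$ is pushed to $1$ if $z_3=1$. By $\Phi_7$, the variable $z_1$ is pushed to $1-z_3$. If $z_1=1$, then $\Phi_6$ pushes all variables in $\Sigma$ to $0$. If $z_3=0$, then $\Phi_5$ pushes $z_2$ to $1$ when $z_1=1$ and $\Sigma=0$, and to $0$ otherwise.

Consequently, a maximal ascent that starts with $z_2=z_3=0$ reaches a point with $z_1=1$ and $\Sigma=0$. It then flips $z_2$, $z_3$, and $z_1$, in this order, and these three variables are never improving again. From then on $z_1=0$, so every monomial that links them to another variable vanishes. We may therefore ignore them and assume that the ascent starts at $0$.

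\medskip\noindent\textit{The execution.} The remaining variables behave as follows.
\begin{itemize}
\item A latch $a_e$ is pushed to the value of $s_e$.
\item A sensor $s_e$ is pushed to $1$ if $a_e=1$ or $d_e=0$, and to $0$ if $a_e=0$ and $d_e\ge1$.
\item A key is pushed to its most recently commanded value, which is initially $0$.
\item If the key $h$ of an experiment is on, every cell is pushed to its starting value. If $h'$ is on, every clamped cell is pushed to its starting value.
\end{itemize}
In particular, once $s_e=a_e=1$, both stay on, and we say that $e$ has \emph{occurred}.

We claim that at all times the following holds for some step, which we call the \emph{current} step, unless all steps are finished. In each earlier step exactly one event has occurred, and the other sensors and latches are off. In each later step all sensors and latches are off. In the current step no latch is on and at most one sensor is on, and the conditions of that sensor hold.

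Indeed, an event of a later step fails its first further condition. An event of an earlier step that has not occurred fails a condition $1-a_{e'}$. The conditions of distinct events of the current step exclude each other. It remains to see that, once a sensor of the current step is on, its conditions continue to hold until its latch turns on. This is clear for conditions on latches. A key that has reached its commanded value keeps it until the next command. In a check step, the cell has its starting value and is pushed to that value. In a read step, the only key that is on is $h'$. Each of $x_v$ and $x_o$ is then either clamped, or pushed to its present value by the term of $\Phi_1$ that belongs to the sensor. This proves the claim. By induction, the event that occurs in the step of a gate carries the correct value of that gate.

Next, the ascent cannot end while a step is current, unless this is a read step with $h=0$ and no sensor on. In every other case, one of the following is improving: a key that differs from its command, the cell of a check step, a sensor of the current step, or its latch.

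The segment of an experiment begins when $h$ turns off, and it ends when a sensor of the read step turns on. At its beginning all cells have been checked, so they are at the starting point. Within the segment, no clamped cell, key, or latch is improving. The only improving sensor is that of the read event whose value is $x_o$, and it is improving exactly when $x_v=1$. Its gain exceeds $10$.

Now let $u$ be a free cell, and consider a monomial that contains $x_u$ and is not part of the device. It contains $z_1$, or a key other than $h'$, or a sensor of the current read step, or a latch that appears in $[\mathrm{one}_u=1]$ or $[\mathrm{zero}_u=1]$. All of these are off. Hence the gain of $u$ is exactly its gain in the device, including the perturbation. This proves (i). For (ii), let $v^*$ be the latch of the event of value $0$ of the last gate.
\end{proof}

\section{Self-Calibration}\label{app:calibration}
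\subsection{Tests and pools}
\begin{proof}[Proof of Lemma~\ref{lem:test}]
In the timer, the gain of a variable of $g^\circ$ differs from $n^\circ+30$ times its gain in $g^\circ$ by at most $n^\circ+9$. By Lemma~\ref{lem:machine}, these variables perform an ascent of $g^\circ$ in which every gain is at least $21$, and they turn $x_a$ on after at least $2^\ell$ steps. The bell has negative field while $x_a=0$. Once $x_a=1$, its field is a number $\gamma_*\in[2,6]$, which is the same in all tests. So no test is stuck. The field of $u$ does not change during a test. Hence $u$ is flipped at most once, and only if its initial gain $\pi$ is positive.

For steepest ascent we take $\gamma=\gamma_*$. Almost surely $\pi\ne\gamma_*$ in all of the finitely many possible tests, because $c_u$ is independent of $\gamma_*$. If $\pi>\gamma_*$, the bell is not flipped before $u$, so $u$ is flipped before the test stops. If $\pi<\gamma_*$, then at each step of the test a flip of larger gain is available. It is a flip in $g^\circ$ while $x_a=0$, then the flip of the bell, and then the flip that ends the segment. So $u$ is not flipped.

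For the other rules we take $\gamma=0$. Let $\pi>0$. The least-index rule flips $u$ before any cell of the timer. The test lasts more than $n^k$ steps, so a rule of delay at most $n^k$ flips $u$ as well. The random rule fails to do so with probability at most $(1-1/n)^{n^2}\le e^{-n}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pools}]
We use the local limit theorem for densities \cite[Chapter~VII]{Pet75}. It states that, for independent and identically distributed variables with a bounded density and finite variance, the density of the normalized sum converges uniformly to the normal density. Hence there is a constant $m_0$ such that, if $m\ge m_0$ and $m/2\le r\le m$, the sum of $r$ independent uniform variables on $[-1,1]$ has density at least $1/m$ on $[-31,31]$.

Fix $m$, write $\delta:=\delta_m$ and $\Delta:=\Delta_m$, and fix $t_0\in[-30,30]$ and a bank. Let $w(S)$ denote the value of an $m$-entry $S$. The incidence vectors of two distinct entries $S,S'$ have a $2\times2$ minor equal to $\pm1$. Conditioning on all other weights shows that $(w(S),w(S'))$ has density at most $1/4$.

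Let $\mathcal E_S$ be the event that $|w(S)-t_0|\le\delta/2$, while $|w(S')-t_0|>2\Delta$ for every other $m$-entry $S'$ of the bank. If $|S|\ge m/2$, then
\[
\Pr(\mathcal E_S)\ge\frac\delta m-2^m\cdot\frac{\delta\cdot4\Delta}{4}=\frac\delta m-\frac\delta{2b}\ge\frac\delta{2m}.
\]
The events $\mathcal E_S$ are disjoint, and at least $2^{m-1}$ entries have $|S|\ge m/2$. So one of these events holds with probability at least $2^m\delta/(4m)\ge1/(4bQ)$. The $4b^3Q$ banks of a pool are independent, so all of them fail with probability at most $e^{-b^2}$.

We take a union bound over all pools, all $m$, and all $t_0\in\delta_m\mathbb Z\cap[-30,30]$. These are $2^bb^{O(1)}$ cases. Every $t\in[-30,30]$ is within $\delta/2$ of such a point $t_0$, and $2\Delta-\delta/2>\Delta$. The lemma follows.
\end{proof}

\subsection{The stages}
\begin{proof}[Proof of Proposition~\ref{prop:calibration}]
We take $b$ large, so that in particular $33\cdot2^{-2b}\le\delta_m$ for all $m\le b$. Set
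\[
\lambda:=\rho_{u_1}/32\in[\tfrac{31}{32},\tfrac{33}{32}],\qquad \theta_u:=c_u-\gamma\in[-27,-19],\qquad J:=2b .
\]
Tests only reveal ratios, so all numbers are measured in the unknown unit $\lambda$. An \emph{$\varepsilon$-estimate} of a real number $w$ is a number $\hat w\in2^{-2b}\mathbb Z$ with $|\lambda\hat w-w|\le\varepsilon$.

We identify the variables of each machine with working cells. Let $g_{m,p}$ be the coefficient in $g_m$ of a working cell or pair $p$. Suppose that we select one entry $S_p$ in each tuning pool, and nothing else. Then the device restricts to a quadratic polynomial in the working cells, with coefficients $c_p+w(S_p)$. We say that the selection \emph{realizes} $g_m$ if
\[
\Bigl|c_p+w(S_p)-\frac{\lambda g_{m,p}}{2^mL}\Bigr|<\frac{\lambda}{2^mL^2}\qquad\text{for all }p .
\]
A gain involves at most $L$ coefficients. After multiplication by $2^mL/\lambda$, each gain therefore differs from the gain in $g_m$ by less than one.

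A \emph{run} of $g_m$ is an experiment with such a selection in which the variables of $g_m$ are free and begin at a starting point of $g_m$, the unused working cells are clamped to $0$, and the alarm cell is the alarm of $g_m$. By Lemma~\ref{lem:machine}, its ascents are those of $g_m$, and it is not stuck. It returns any one output bit that we choose, so $m$ runs of $g_m$ solve one subset sum problem.

The algorithm has stages $m=m_0,\dots,b$. We show that, for an absolute constant $C_1$ and $\varepsilon_m:=C_1b\delta_m$, it knows the following at the end of stage $m$:
\begin{itemize}
\item[(I)] $\varepsilon_m$-estimates of all $\theta_u$ and of the coefficients of all monomials of the device that contain a working cell,
\item[(II)] a selection that realizes $g_{m+1}$.
\end{itemize}
After stage $b$, the algorithm performs one run of $g_{b+1}$, which proves the proposition. We now describe stage $m$ and write $\delta:=\delta_m$.

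\medskip\noindent\textit{Step 1: lists.} A list of entries of a pool \emph{hits} $t$ if it contains an entry whose value is within $\delta$ of $t$. Denote the auxiliary pools on $u$ by $\mathcal P_0,\dots,\mathcal P_3$. We compute lists of $m$-entries, of size $b^{O(1)}$, as follows:
\begin{itemize}
\item for the tuning pool on $p$, a list that hits $\lambda g_{m+1,p}/(2^{m+1}L)-c_p$,
\item for each $u$ and $j\in[J]$, and for the $j$-th rung pool of each family on $u$, a list that hits every $t$ with $|t-\rho_u2^{-j}|\le16\delta$,
\item for each $u$ and $j\in[J]$, and for each of $\mathcal P_1$ and $\mathcal P_2$, a list that hits every $t$ with $|t+\rho_u2^{-j}|\le16\delta$,
\item for each $u$, a list for $\mathcal P_0$ that hits $-\theta_u+10\delta$, and a list for $\mathcal P_3$ that hits $-15\delta$.
\end{itemize}
All these targets lie in $[-30,30]$. If $m=m_0$, we list all $m_0$-entries of the pool, which suffices by Lemma~\ref{lem:pools}.

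Let $m>m_0$, and put $\varepsilon:=\varepsilon_{m-1}$. For each list, the estimates of stage $m-1$ give a number $\hat t\in2^{-2b}\mathbb Z$ such that $|\lambda\hat t-t|\le\varepsilon+17\delta$ for every $t$ that the list has to hit. For each bank of the pool, we run $g_m$, using the selection of stage $m-1$, to find an $m$-entry $S$ that minimizes $|\hat w(S)-\hat t|$. Here $\hat w(S)$ is the sum of the estimates of the weights in $S$. The list consists of these entries, one per bank.

To see that it hits $t$, consider the bank and the entry $S$ that Lemma~\ref{lem:pools} provides for $t$. For every $m$-entry $S'$ of this bank, the numbers $\lambda(\hat w(S')-\hat t)$ and $w(S')-t$ differ by at most $(b+1)\varepsilon+17\delta$. Since $Q\ge b^4$, we have
\[
(b+1)\varepsilon+18\delta=O(b^2\delta)\le\Delta_m/2 .
\]
Hence $\lambda|\hat w(S')-\hat t|$ is at most $\Delta_m/2$ for $S'=S$, and it is greater than $\Delta_m/2$ for $S'\ne S$. So $S$ is in the list.

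\medskip\noindent\textit{Step 2: ladders.} Fix a working cell $u$ and one of its two families of rung pools. We find entries of the $J$ pools of this family whose values $R_1,\dots,R_J$ satisfy
\begin{equation}\label{eq:ladder}
|R_j-\rho_u2^{-j}|\le32\delta .
\end{equation}
We call them a \emph{ladder}. Let $R_0:=\rho_u$ be the weight of the unit selector, and suppose that $R_{j-1}$ has been found.

In this step the other working cells are clamped to $0$, and $u$ starts at $0$. A test then tells us whether $\theta_u$ plus the sum of the selected values is positive. We identify entries with their values. Consider all tuples $(Y,Z_0,Z_1,Z_2)$, where $Y$ is in the list of the $j$-th rung pool, and $Z_0,Z_1,Z_2$ are in the lists of $\mathcal P_0,\mathcal P_1,\mathcal P_2$ for this $j$. Each tuple defines four numbers
\[
X_0:=\theta_u+Z_0,\qquad X_1:=X_0+Y+Z_1,\qquad X_2:=X_0+Y+Z_2,\qquad X_3:=X_0+R_{j-1}+Z_1+Z_2 .
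\]
Within each of these sums, the entries come from different pools. So we can test whether $X_i>0$. We can also determine the \emph{height} of $X_i$, by which we mean the number of entries $Z$ in the list of $\mathcal P_3$ with $X_i+Z>0$. Among the tuples with $X_0,\dots,X_3>0$, we choose one whose largest height is as small as possible, and we set $R_j:=Y$.

By \eqref{eq:ladder} for $j-1$, the number $R_{j-1}/2$ is within $16\delta$ of $\rho_u2^{-j}$. So the lists contain a tuple in which $Y$ is within $\delta$ of $R_{j-1}/2$, both $Z_1$ and $Z_2$ are within $\delta$ of $-R_{j-1}/2$, and $Z_0$ is within $\delta$ of $-\theta_u+10\delta$. For this tuple, all $X_i$ lie in $[7\delta,13\delta]$.

The height is nondecreasing in $X_i$, and the list of $\mathcal P_3$ has an entry in $[-16\delta,-14\delta]$. Hence every number above $16\delta$ has a greater height than every number up to $13\delta$. It follows that the chosen tuple has all $X_i\in(0,16\delta]$. Therefore
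\[
|2R_j-R_{j-1}|=|X_1+X_2-X_3-X_0|\le32\delta ,
\]
which gives \eqref{eq:ladder} for $j$. We build a ladder in both families of every working cell.

\medskip\noindent\textit{Step 3: measurement.} Fix $u$ and one of its ladders. For an integer $i=\sum_{j=1}^Ji_j2^{J-j}$ with $i_j\in\{0,1\}$, selecting the rungs with $i_j=1$ adds $D(i):=\sum_ji_jR_j$ to the field of $u$. By \eqref{eq:ladder},
\[
|D(i)-\rho_ui2^{-J}|\le32J\delta,\qquad D(0)=0,\qquad D(2^J-1)\ge30 .
\]
Consider a setting of the other working cells and of the selectors outside the family of this ladder, in which $u$ has a field $X\in[-23,-9]$. A test that starts with $x_u=0$ decides whether $X+D(i)>\gamma$. This is false for $i=0$ and true for $i=2^J-1$. Bisection finds an $i$ for which it is false, while it is true for $i+1$. No monotonicity of $D$ is needed for this. Then $i2^{-J}$ is within $O(b\delta)$ of $(\gamma-X)/\rho_u$.

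A test that starts with $x_u=1$ decides whether $X+D(i)<-\gamma$. This is true for $i=0$ and false for $i=2^J-1$. In the same way we obtain $(-\gamma-X)/\rho_u$ up to $O(b\delta)$. Together, these two numbers determine $X/\rho_u$ and $\gamma/\rho_u$ up to $O(b\delta)$.

We apply this to the fields
\[
c_u,\qquad c_u+w,\qquad c_u+c_{uv},\qquad c_u+c_{uv}+w',
\]
where $w$ is the weight of a selector in a pool on $u$, and $w'$ is the weight of a selector on $\{u,v\}$, possibly a link selector. The last two fields arise by clamping $x_v$ to $1$. All these fields lie in $[-23,-9]$. If $w$ belongs to a rung pool, we use the ladder of the other family. By taking differences, we learn $\theta_u/\rho_u$, and $w/\rho_u$ for every coefficient $w$ of a monomial that contains $x_u$, with error $O(b\delta)$. For $w=\rho_u$ this is trivial.

In particular, for $u\ne u_1$ we learn $\kappa_u/\rho_u$ and $\kappa_u/\rho_{u_1}$. Both are at least $7/33$, so we learn their quotient $\rho_u/\rho_{u_1}$ with error $O(b\delta)$. Since $w/\lambda=32(w/\rho_u)(\rho_u/\rho_{u_1})$, rounding gives $O(b\delta)$-estimates of all the required numbers. The implied constant is absolute and does not depend on the estimates of earlier stages. We let $C_1$ be this constant, which establishes (I).

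\medskip\noindent\textit{Step 4: tuning.} From the list of the tuning pool on $p$, we choose an entry $S_p$ that minimizes $|\hat c_p+\hat w(S_p)-g_{m+1,p}/(2^{m+1}L)|$, using the new estimates. Since the list hits its target,
\[
\Bigl|c_p+w(S_p)-\frac{\lambda g_{m+1,p}}{2^{m+1}L}\Bigr|\le\delta+2(b+1)\varepsilon_m=O\Bigl(\frac{2^{-m}}{b^2L^2}\Bigr)<\frac{\lambda}{2^{m+1}L^2}.
\]
This establishes (II).

\medskip
There are at most $b$ stages. Each performs $b^{O(1)}$ experiments and arithmetic operations on numbers of polynomial length. All experiments are tests or runs, so none is stuck. Finally, we cut the algorithm off at this polynomial number of steps, so that the bound also holds when the hypotheses fail.
\end{proof}

\section{Lower Bounds}\label{app:bounds}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume $k\ge2$. Let $g_{b+1}$ be the machine for $F$ and $T=2^{b+1}$. We let the algorithm of Proposition~\ref{prop:calibration} start its last run at the starting point for $y$, read the first output variable, and output its complement. We apply Lemma~\ref{lem:control} to this algorithm, take the disjoint union of $b$ copies of the resulting instance, and order the working cells first. Let $v^*$ be the output node of the first copy.

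For every timer with at most $b$ cells, the number of nodes satisfies $b\le n\le b^{C_0}$ with an absolute constant $C_0$. We choose $\ell:=\lceil(kC_0+1)\log_2b\rceil$. Then $2^\ell>n^k$, and the timer has $O(\ell)\le b$ cells for large $b$. By Lemmas~\ref{lem:machine} and~\ref{lem:control}, all base coefficients are at most $b^{O(k)}$ in absolute value. Dividing the polynomial by one plus the largest of these absolute values gives a perturbed instance with $\sigma\ge b^{-O(k)}$ and the same ascents.

With probability $1-o(1)$, the conclusion of Lemma~\ref{lem:pools} holds in all copies. By Lemma~\ref{lem:test}, the tests in each copy are answered according to one threshold. For the random rule this fails with probability at most $ne^{-n}$, since the algorithms perform at most $n$ tests in total.

The point $0$ has $z_2=z_3=0$ in every copy. A uniformly random point has this property in at least one copy with probability $1-(3/4)^b$. A maximal ascent of the union restricts to a maximal ascent of such a copy. By Lemma~\ref{lem:control} and Proposition~\ref{prop:calibration}, it performs all experiments of the algorithm there. The last run takes at least $2^{b+1}$ steps by Lemma~\ref{lem:machine}. This proves (i), and Lemma~\ref{lem:control}(ii) gives (ii).

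For (iii), follow steepest ascent from $0$ until the last run begins in the first copy. Every maximal ascent from this point extends the ascent so far to a maximal ascent from $0$, so Lemma~\ref{lem:control}(i) applies to it. The selection in use realizes $g_{b+1}$. Hence the ascent performs at least $2^{b+1}$ flips in this copy before the run can stop.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:all}]
Apply Theorem~\ref{thm:general} to the identity map on one bit, for all large $b$, and set $\eta:=1/C_0$. Then $2^b\ge2^{n^\eta}$ and $\sigma\ge n^{-O(k)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
Take a Turing machine that decides the language in polynomial space. Encode its configurations on the given word by bit strings whose first bit is $1$ exactly in the accepting state. Let $F$ perform one step and fix the halting configurations, and let $y$ be the initial configuration. Choose $b$, polynomial in the length of the word and at least this length, so that $F$ has at most $b$ bits and $b$ gates. The Turing machine halts within $2^b$ steps, so the first bit of $F^{2^{b+1}}(y)$ tells whether it accepts. Theorem~\ref{thm:general}(ii) completes the proof.
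\end{proof}

\end{document}
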